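# Disorder-induced layering of Solid-On-Solid interfaces: first-order transitions for $d\ge3$ and rounding for $d=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lacoin showed that the free energy of the low-temperature two-dimensional Solid-On-Solid model with disordered pinning is asymptotic, at the localization threshold, to a piecewise affine function. He asked whether the corners of this function correspond to true first-order transitions. We answer this question in every dimension $d\ge2$. For $d=2$ the free energy is continuously differentiable. For $d\ge3$ it has infinitely many first-order transitions. We determine their positions and jumps asymptotically, and deduce the sharp critical behaviour for $d\ge3$.

## 1. Introduction

Let $B_r(x)$ be the sup-norm ball in $\mathbb Z^d$, and $B_r=B_r(0)$. For finitely supported $\phi:\mathbb Z^d\to\mathbb Z$ let $H(\phi)=\sum|\phi_x-\phi_y|$, the sum being over nearest-neighbour edges. Let $(\omega_x)$ be i.i.d., centred and non-constant, with $\lambda(t)=\log\mathbb Ee^{t\omega_0}<\infty$ for all real $t$. For $\alpha>0$ and $h\in\mathbb R$ put
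$$\zeta_x=e^{h+\alpha\omega_x-\lambda(\alpha)},\qquad \sigma^2=e^{\lambda(2\alpha)-2\lambda(\alpha)}-1 .$$
With boundary height $m$, the interface is $m+\phi$. A site $x$ is a *contact* if $m+\phi_x=0$, and $\delta_x$ is the indicator of this event. Let
$$\mathcal Z^m_\Lambda=\sum_{\phi=0\text{ off }\Lambda}e^{-\beta H(\phi)}\prod_{x\in\Lambda}\zeta_x^{\delta_x},\tag{1}$$
and let $\nu^m_\Lambda$ be the corresponding Gibbs measure. The superscript $\circ$ refers to the pure model $\zeta\equiv1$. By [L, §2.2], the excess free energy
$$F(h)=\lim_{N\to\infty}|B_N|^{-1}\,\mathbb E\log(\mathcal Z^m_{B_N}/\mathcal Z^\circ_{B_N})$$
exists, does not depend on $m$, is convex, and vanishes for $h\le0$. Its derivative is the contact fraction.

For large $\beta$, let $p_n$ be the probability that $\phi_0=n$ in the infinite-volume pure model, and put
$$\theta=\lim_{n\to\infty}e^{2d\beta n}p_n,\qquad G(h)=\max_{n\ge0}\Big(\theta e^{-2d\beta n}h-\tfrac12\sigma^2\theta^2e^{-4d\beta n}\Big)\quad(h>0).$$

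**Previous results.** Lacoin [L] proved that, for $d=2$ and large $\beta$, $F(h)=G(h)+O(h^{2+c})$ as $h\downarrow0$, for some $c>0$. He expected this to extend to $d\ge3$, and left open whether $F$ itself has corners. First-order layering transitions are known for the homogeneous model above a hard wall [L2]. For the disordered hard-wall model in $d=2$, Choi [C] recently obtained the leading asymptotics of the free energy and left the layering question open. For the lattice free field in $d\ge3$, the asymptotics is a pure quadratic [GL].

**Theorem 1.** *Let $d\ge3$, $\beta\ge\beta_0(d)$ and $\alpha>0$. There is a sequence $h_n\downarrow0$, defined for all large $n$, with the following properties.*

(a) $h_n=\frac{\sigma^2}{2}(p_n+p_{n+1})+O(p_n^{4/3})$.

(b) *$F$ is not differentiable at $h_n$. More precisely,*
$$F'(h_n+)=p_n+O(p_n^{4/3}),\qquad F'(h_n-)=p_{n+1}+O(p_n^{4/3}).$$

(c) *At $h=h_n$ the heights $n$ and $n+1$ coexist: for $s\in\{n,n+1\}$ and all large $N$, we have $\mathbb E\,\nu^s_{B_N}(\text{the height at }0\text{ is }s)\ge0.9$.*

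(d) *$F(h)=G(h)+O(h^{7/3})$ as $h\downarrow0$.*

**Theorem 2.** *Let $d=2$, $\beta\ge\beta_0$ and $\alpha>0$. Then $F\in C^1(\mathbb R)$.*

For $d\ge3$ we do not exclude further corners in $(h_n,h_{n-1})$. By (b), the total size of their jumps is $O(p_n^{4/3})$.

**Method.** Heights $n$ and $n+1$ behave like two phases in a weak random field. The proofs of coexistence for random-field models in [BK, DZ] use a symmetry exchanging the phases. There is no such symmetry here, so we tune $h$ scale by scale, and at each scale we bound the difference of the two free energies by a boundary term. This is a version of the Imry–Ma argument (compare [FFS]).

We also use walls in the spirit of Dobrushin [D], disagreement percolation [B], Zahradník's resummation of unstable phases [Z], the Bernoulli reference weight of [GL, L], and the device of tolerating a few bad boxes per scale [DK]. Theorem 2 follows the scheme of Aizenman and Wehr [AW], with the FKG inequality of [LO] and a moment bound that handles the unbounded heights.

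**Conventions.** Constants $C_d$ depend only on $d$. Constants $c$, $C$ and $O(\cdot)$ may also depend on $\beta$, $\alpha$ and the law of $\omega$. We write $\partial A$ for the outer vertex boundary of $A$. Sites are ordered lexicographically, and $A_{\le x}=\{y\in A:y\le x\}$. In Sections 2–5, $d\ge3$.

## 2. Walls and locality

A *cell* is a translate of $\{0,1\}^d$. It is *active* for $\phi$ if $\phi$ is not constant on it. A *wall* is a nonzero finitely supported $\psi:\mathbb Z^d\to\mathbb Z$ whose active cells form a connected family, two cells being adjacent when they intersect.

The *carrier* $S(\psi)$ is the union of the active cells. The *interior* $I(\psi)$ is the union of the finite components of $S(\psi)^c$. The *hull* is $V(\psi)=S(\psi)\cup I(\psi)$. It is connected, and $\psi$ vanishes outside it. We write $\operatorname{diam}\psi$ for its sup-norm diameter. The first and last points of $V(\psi)$ lie in $S(\psi)$.

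Every finitely supported $\phi$ is uniquely a sum of walls with disjoint carriers, and $H$ is additive over these walls. Indeed, the restriction of $\nabla\phi$ to one component of active cells sums to zero around every lattice square, so it is the gradient of a wall.

If two walls have disjoint carriers, then either their hulls are disjoint, or one hull lies in the interior of the other wall. The walls of $\phi$ therefore form a forest, whose roots we call *external*.

We have $\operatorname{diam}\psi\le|S(\psi)|\le C_dH(\psi)$, and at most $C_d^k$ walls satisfy $H(\psi)=k$ and $0\in V(\psi)$. We choose $\beta_0(d)$ so that, for $\beta\geq\beta_0$,
$$(2d+3)|S(\psi)|\le\tfrac\beta4H(\psi),\qquad\sum_{\psi:\,0\in V(\psi)}|V(\psi)|\,e^{\operatorname{diam}\psi-\beta H(\psi)/10}\le10^{-d}.\tag{2}$$

Define $Z^m_\Lambda$ as in (1), but summing over those $\phi$ all of whose hulls lie in $\Lambda$. Let $\mu^m_\Lambda$ be the associated measure. For the pure model we write $Z^\circ_\Lambda$, $P_\Lambda$, $E_\Lambda$. Then $Z^m_\Lambda=Z^{-m}_\Lambda$, and $Z^m_{B_{N+1}}=\mathcal Z^m_{B_N}$ for $m\ne0$. For disjoint $A,A'$,
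$$Z^m_{A\cup A'}\ge Z^m_AZ^m_{A'},\tag{3}$$
with equality if no edge joins $A$ to $A'$. Let $Z^m(\psi)$ be the part of $Z^m_{V(\psi)}$ that comes from configurations containing the wall $\psi$.

The *restricted ensemble* admits only walls of diameter at most a given $\ell$. It also satisfies (3).

A *chain* is a sequence of walls $\psi_1,\dots,\psi_j$ in which consecutive hulls intersect, and hulls with distinct indices of equal parity are disjoint. Let $\mathrm{TV}_x(\Lambda,r)$ be the total variation distance between the laws of $(\phi_x,\mathbf 1\{x\text{ lies in a hull}\})$ in the domains $\Lambda$ and $\Lambda\cap B_r(x)$.

**Lemma 1.** *Take either ensemble, any $m$, and any positive site weights in place of $\zeta$. Suppose $w(\psi)\ge Z^m(\psi)/Z^m_{V(\psi)}$ for all admitted walls.*

(a) *We have $\mathrm{TV}_x(\Lambda,r)\le2e^{-r}\Theta(\Lambda)$, where*
$$\Theta(\Lambda)=1+\sum_{\text{chains with hulls in }\Lambda}\ \prod_iw(\psi_i)e^{\operatorname{diam}\psi_i}.$$

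(b) *Let $\kappa>0$. If $\sum_{\psi:\,y\in V(\psi)}w(\psi)|V(\psi)|e^{\kappa\operatorname{diam}\psi}\le\frac12$ for all $y\in B_r(x)$, then $\mathrm{TV}_x(\Lambda,r)\le2e^{-\kappa r}$.*

*Proof.* Given walls $\psi_i$ with disjoint hulls in $\Lambda$, they are all external with probability
$$Z^m_{\Lambda\setminus\bigcup V(\psi_i)}\prod_i Z^m(\psi_i)\big/Z^m_\Lambda.$$
By (3), this is at most $\prod_i w(\psi_i)$.

Take independent samples in the two domains. Join an external wall of one sample to an external wall of the other if their hulls meet. Consider the cluster, possibly empty, of the external walls whose hulls contain $x$. If all its hulls lie in $B_r(x)$, exchange the two samples on the union of these hulls. This is a weight-preserving involution of that event, and it exchanges the two observables at $x$.

Hence $\mathrm{TV}_x(\Lambda,r)$ is at most the probability that the cluster leaves $B_r(x)$. In that case it contains a chain that alternates between the samples, has $x\in V(\psi_1)$, and first leaves $B_r(x)$ at its last hull. The diameters along such a chain sum to at least $r$. A given chain occurs with probability at most $2\prod_i w(\psi_i)$. This proves (a). For (b), sum over the walls of the chain from last to first. ∎

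By (2), part (b) applies to the pure model with $w=e^{-\beta H}$ and $\kappa=1$. In particular $p_m=\lim_N P_{B_N}(\phi_0=m)$ exists.

Let $\iota_j=\min\{H(\mathbf 1_A):j\le|A|<\infty\}$. Then $\iota_1=2d$, $\iota_2=4d-2$ and $\iota_j\to\infty$. Note that $0.9\,\iota_2\ge3d$.

**Lemma 2.** (a) *Let $|A|=j$. Consider the families $\Gamma$ of walls with disjoint carriers whose hulls all meet $A$, and whose sum has modulus at least $m$ on $A$. Then $\sum_\Gamma e^{-\beta H(\Gamma)}\le e^je^{-0.9\beta m\iota_j}$.*

(b) *In either ensemble, $P_\Lambda(\phi_x=m)\le Ce^{-2d\beta|m|}$. Moreover, $p_m>0$ and $p_m=\theta e^{-2d\beta m}+O(e^{-3d\beta m})$ for $m\ge0$, with $\theta>0$.*

*Proof.* (a) The coarea formula gives $H(\Gamma)\ge m\iota_j$, and (2) gives $\sum_\Gamma e^{-\beta H(\Gamma)/10}\le e^j$.

(b) Deleting walls shows that a family $\Gamma$ is present with $P_\Lambda$-probability at most $e^{-\beta H(\Gamma)}$. So, by (a), the probability that $\phi\ge m$ both at $x$ and at some neighbour of $x$ is $O(e^{-3d\beta m})$.

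Among configurations with $\phi<m$ at all neighbours of $x$, adding $\mathbf 1_{\{x\}}$ is a bijection from $\{\phi_x=m\}$ to $\{\phi_x=m+1\}$. It preserves the active cells and increases $H$ by $2d$. Thus
$$P_\Lambda(\phi_x=m+1)=e^{-2d\beta}P_\Lambda(\phi_x=m)+O(e^{-3d\beta m}).$$
This gives the upper bound and the expansion. Finally, with probability at least $\frac12$ no hull meets $B_1$. Adding $m\mathbf 1_{\{0\}}$ to such configurations gives $p_m\ge\frac12e^{-2d\beta m}$. ∎

## 3. Estimates at the first scale

From now on $n$ is large, and $o(1)$ refers to $n\to\infty$. Put
$$\varepsilon=e^{-2d\beta n},\qquad\bar h=\tfrac{\sigma^2}2(p_n+p_{n+1}),\qquad\mathcal I=[\bar h-\varepsilon^{5/4},\bar h+\varepsilon^{5/4}],\qquad\ell=2n^2,\qquad R_0=n^5.$$
All estimates are uniform in $h\in\mathcal I$.

A height $m$ is *stable* if $|m|\in\{n,n+1\}$, and *unstable* otherwise. The letter $s$ always denotes $n$ or $n+1$. A wall is *large* if its diameter exceeds $\ell$. We write $Y^m_\Lambda$ and $Y^\circ_\Lambda$ for the restricted partition functions. The two ensembles coincide in $B_{n^2}(x)$, so in both of them
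$$P_\Lambda(\phi_x=m)=p_m+O(e^{-n^2})\quad\text{if }B_{n^2}(x)\subset\Lambda.\tag{4}$$

Take boundary height $s$. For $z\in\mathbb Z^d\cup\{\infty\}$ let $\Xi_z=\prod_{y<z}\zeta_y^{\delta_y}$, and set $q_y(\Lambda)=E_\Lambda[\Xi_y\delta_y]/E_\Lambda\Xi_y$. This quantity depends only on the disorder in $\Lambda_{<y}$, and
$$E_\Lambda\Xi_\infty=\prod_{y\in\Lambda}\big(1+q_y(\Lambda)(\zeta_y-1)\big).\tag{5}$$
Let $\Psi(q)=\mathbb E\log(1+q(\zeta_0-1))$. All moments of $\zeta_0^{\pm1}$ are finite, so
$$\Psi'(q)=h-\sigma^2q+O(h^2+q^2),\qquad0\le q\le1.\tag{6}$$

Let $\mathcal N$ be the number of contacts. Let $E_\psi$ denote expectation for the configuration $\psi+\phi$ with $\phi\sim P_{I(\psi)}$. Put
$$e_j(\psi)=e^{-\beta H(\psi)}E_\psi[\Xi_z;\mathcal N\ge j],\qquad\Sigma_j=\sum_{V(\psi)\subset B_{R_0}(x)}e_j(\psi).$$
Call $x$ *regular* if $\Sigma_1\le\varepsilon^{4/5}$ and $\Sigma_2\le\varepsilon^{7/5}$ for both values of $s$ and all $z$.

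**Lemma 3.** (a) *For every fixed $K$, a site is irregular with probability $O(\varepsilon^K)$.*

(b) *If $x$ is regular and $y\in\Lambda\subset B_{R_0}(x)$, then in either ensemble*
$$E_\Lambda\Xi_z=1+O(\varepsilon^{4/5}),\qquad q_y(\Lambda)=E_\Lambda\delta_y+O(\varepsilon^{7/5}),$$
$$\mu^s_\Lambda(\delta_y)=\zeta_yE_\Lambda\delta_y+O\big((1+\zeta_y)\varepsilon^{7/5}\big).$$

(c) *If $x$ is regular, then in the restricted ensemble $q_x(U)=q_x(U\cap B_{n^4}(x))+O(e^{-n^2/2})$ for every finite $U\ni x$.*

*Proof.* (a) By a union bound over $2(|B_{R_0}|+1)$ cases, we may fix $s$ and $z$. Lemma 2(a) bounds the pure version of $\Sigma_j$:
$$\Sigma_j^\circ\le(e|B_{R_0}|)^j\varepsilon^{0.9\iota_j/(2d)}.$$
Fix $j$ with $0.9\iota_j/(2d)>K+3$. We have $\mathbb E\Sigma_j\le e^{h|B_{R_0}|}\Sigma_j^\circ\le2\Sigma_j^\circ$. By Markov's inequality, outside an event of probability $O(\varepsilon^{K+1})$,
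$$\Sigma_j\le\varepsilon^2\quad\text{and}\quad\max_{B_{R_0}(x)}\zeta\le\varepsilon^{-1/(20j)}.$$
Then $\Sigma_i\le\varepsilon^{-1/20}\Sigma_i^\circ+\varepsilon^2$ for $i=1,2$. This suffices, because $\Sigma_1^\circ\le\varepsilon^{0.9-o(1)}$ and $\Sigma_2^\circ\le\varepsilon^{1.5-o(1)}$.

(b) Given the external walls, their interiors are independent. Summing over the set of external walls whose hulls contain contacts gives
$$E_\Lambda[\Xi_z;\mathcal N\ge1]\le e^{\Sigma_1}-1\le2\varepsilon^{4/5},\qquad E_\Lambda[\Xi_z;\mathcal N\ge2]\le\Sigma_2+e^{\Sigma_1}-1-\Sigma_1\le2\varepsilon^{7/5}.$$
These bounds include the case $\Xi_z\equiv1$. If there is no contact, then $\Xi_z=1$. If $y$ is the only contact, then $\Xi_y=1$ and $\Xi_\infty=\zeta_y$. Since $E_\Lambda\delta_y\le C\varepsilon$, the three estimates follow.

(c) Use the site weights $\zeta_y$ for $y<x$ and $1$ elsewhere. By (b), for admitted walls meeting $B_{n^4}(x)$ we may take $w(\psi)=2(e^{-\beta H(\psi)}+e_1(\psi))$. With $\kappa=1/\ell$, the sum in Lemma 1(b) is at most $2\cdot10^{-d}+2e(\ell+1)^d\varepsilon^{4/5}\le\frac12$. ∎

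The next lemma shows that unstable heights pay a cost proportional to their volume.

**Lemma 4.** *Let $0\le m<n$ and $s=n$, or let $m>n+1$ and $s=n+1$. For each finite $U$ there is a function $M^m_U\ge0$ of the disorder in $U$, with $\mathbb E\sqrt{M^m_U}\le1$, such that*
$$Y^m_U\le Z^s_U\,M^m_U\exp\big(-a|U|+|\partial U|+C\,\#\{\text{irregular sites of }U\}\big).$$
*Here $a=c\varepsilon^2$, and $c,C>0$ do not depend on $m$, $n$ or $U$.*

*Proof.* Let $p=p_s$ and $u=\Psi'(p)$. Put $\Pi=\prod_{x\in U}(1+p(\zeta_x-1))$ and $\hat Y^m=Y^m_U/Y^\circ_U$. By (6), $|u|\asymp\varepsilon$, with $u<0$ if $s=n$ and $u>0$ if $s=n+1$. For $\delta\in\{0,1\}$,
$$\mathbb E\frac{\zeta_0^\delta}{1+p(\zeta_0-1)}=1+u(\delta-p)\le e^{u(\delta-p)}.$$
Let $P^t$ be the restricted measure in $U$ with boundary height $m$ and constant site weight $e^t$. Then
$$\log\mathbb E[\hat Y^m/\Pi]\le\int_0^u\sum_{x\in U}\big(P^t(\delta_x)-p\big)\,dt.$$
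Lemma 1(b) applies to $P^t$ with $w=2e^{-\beta H}$ and $\kappa=1$. In $B_{n^2}(x)$ the tilt changes probabilities by a factor $1+o(1)$. Hence $P^t(\delta_x)=(1+o(1))p_m+O(e^{-n^2})$ whenever $B_{n^2}(x)\subset U$.

By Lemma 2(b), this probability is at least $2p$ if $m<n$, and at most $p/2$ if $m>n+1$. At most $|B_{n^2}||\partial U|$ sites of $U$ have $B_{n^2}(x)\not\subset U$. Therefore
$$\log\mathbb E[\hat Y^m/\Pi]\le-c\varepsilon^2|U|+o(1)|\partial U|.\tag{7}$$

Next let $K=\sum_{x\in U}(p-q_x)\Psi'(q_x)$, where $q_x=q_x(U)$ is taken in the restricted ensemble at height $s$. We have
$$\mathbb E\frac{1+p(\zeta_0-1)}{1+q(\zeta_0-1)}=1+(p-q)\Psi'(q).$$
Using (5) and integrating the disorder from the last site to the first, we get $\mathbb E[e^{-K}\Pi/\hat Y^s]\le1$.

Every term of $K$ is $O(1)$. By Lemma 3 and (6), the term at $x$ is $O(\varepsilon^2)$ if $x$ is regular. By (4) it is $O(\varepsilon^{12/5})$ if in addition $B_{n^4}(x)\subset U$. So
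$$K\le o(\varepsilon^2)|U|+o(1)|\partial U|+C\,\#\{\text{irregular sites of }U\}.\tag{8}$$
Set
$$M^m_U=\frac{\hat Y^m/\Pi}{\mathbb E[\hat Y^m/\Pi]}\cdot\frac{e^{-K}\Pi}{\hat Y^s}.$$
Cauchy–Schwarz gives $\mathbb E\sqrt{M^m_U}\le1$. The stated inequality follows from (7), (8) and $Y^s_U\le Z^s_U$. ∎

We now compare the two stable heights. For $x\in A$ define
$$\Delta(A)=\log\frac{Z^n_A}{Z^{n+1}_A},\qquad g^s_x(A)=\log\frac{Z^s_{A_{\le x}}}{Z^s_{A_{<x}}}.$$
Thus $\Delta(A)=\sum_{x\in A}(g^n_x-g^{n+1}_x)(A)$.

**Lemma 5.** $f_0(h):=\mathbb E(g^n_0-g^{n+1}_0)(B_{R_0})=(p_n-p_{n+1})(h-\bar h)+O(\varepsilon^{7/3})$.

*Proof.* For $\Lambda\subset B_{R_0}$, equations (5), (6) and Lemma 3 give
$$\mathbb E\log(Z^s_\Lambda/Z^\circ_\Lambda)=\sum_{y\in\Lambda}\mathbb E\Psi(q_y(\Lambda))=\sum_{y\in\Lambda}\Psi(E_\Lambda\delta_y)+O(\varepsilon^{7/3}).$$
Let $Q=B_{n^2}$. In the term indexed by $y$ we may replace $\Lambda$ by $\Lambda\cap(y+Q)$, with error $O(e^{-n^2})$.

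Subtract the resulting expressions for $\Lambda=(B_{R_0})_{\le0}$ and $\Lambda=(B_{R_0})_{<0}$. Only the terms with $y\in Q$ remain. Translating each of them by $v=-y$ gives a telescoping sum:
$$\sum_{v\in Q}\big[\Psi(E_{Q_{\le v}}\delta_0)-\Psi(E_{Q_{<v}}\delta_0)\big]=\Psi(E_Q\delta_0)=\Psi(p_s)+O(e^{-n^2}).$$
Hence $f_0=\Psi(p_n)-\Psi(p_{n+1})+O(\varepsilon^{7/3})$, and (6) concludes the proof. ∎

## 4. Induction on scales

Let $b=50d^2$ and
$$L_k=R_k^b,\qquad R_{k+1}=L_k^b,\qquad\rho_k=R_k^{10d},\qquad\pi_k=\varepsilon^{12d\,b^{2k}},\qquad t_k=2\pi_k^{1/5}.$$
For every fixed $C$, once $n$ is large, we have $L_{k+1}^C\le\pi_k^{-1}$ and $\pi_{k+1}^{-C}\le e^{R_k}$ for all $k\ge0$. We use these two relations freely. All constants below are independent of $k$.

Take $w^s(\psi)=Z^s(\psi)/Z^s_{I(\psi)}$. This is allowed in Lemma 1 because $Z^s_\Lambda$ increases with $\Lambda$. From now on $\Theta(\Lambda)$ is the larger of the two resulting quantities for $s=n,n+1$. It also increases with $\Lambda$. For $x\in A$ put
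$$\operatorname{err}_x(A,r)=\sum_s\Big(|g^s_x(A)-g^s_x(A\cap B_r(x))|+\mathrm{TV}^s_x(A,r)\Big).$$

The quantity $e^{-g^s_x(A)}$ is the probability, in the domain $A_{\le x}$, that $x$ lies in no hull. If a hull in this domain contains $x$, then so does its carrier. So (3) gives
$$e^{g^s_x(A)}\le1+\sum_{x\in V(\psi)\subset A_{\le x}}w^s(\psi)\le\Theta(A).$$
Together with Lemma 1(a), this yields
$$\operatorname{err}_x(A,r)\le8e^{-r}\Theta(A)^2.\tag{9}$$

Define
$$X_j(x,A)=(g^n_x-g^{n+1}_x)(A\cap B_{R_j}(x)),\qquad X_j(x)=X_j(x,\mathbb Z^d),\qquad f_j(h)=\mathbb EX_j(0).$$
Put $\bar X_j=X_j-f_j$ and $X_{-1}=\bar X_{-1}=0$. Each $f_j$ is continuous in $h$. Let
$$\eta_0(x)=\max_{A\ni x}|X_0(x,A)|,\qquad\eta_j(x)=\max_{x\in A\subset B_{R_j}(x)}\operatorname{err}_x(A,R_{j-1})\quad(j\ge1).$$
Then $|X_j(x,A)-X_{j-1}(x,A)|\le\eta_j(x)$ for all $j\ge0$. Comparison with the pure model gives $0\le g^s_x(A)\le1+2\sum_{y\in A}|\log\zeta_y|$. Hence
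$$\eta_j(x)+|X_j(x)|\le C\sum_{y\in B_{R_j}(x)}(1+|\log\zeta_y|).\tag{10}$$

Call $x$ *$k$-bad* if $\Theta(B_{L_k}(x))>e^{R_k/4}$. This event depends only on the disorder in $B_{L_k}(x)$. The induction hypothesis is
$$(\mathrm H_k)\qquad\mathbb P(0\text{ is }k\text{-bad})\le\pi_k,\qquad\mathbb P\big(\eta_j(0)>e^{-R_{j-1}/3}\big)\le\pi_{j-1}^{1/2}\quad(1\le j\le k).$$
By Lemma 3(b), $\eta_0\le C\varepsilon^{4/5}$ at regular sites. So (10) and Cauchy–Schwarz show that under $(\mathrm H_k)$,
$$\mathbb E\eta_0\le C\varepsilon^{4/5},\qquad\mathbb E\eta_j\le\pi_{j-1}^{1/5}\quad(1\le j\le k).\tag{11}$$

**Proposition 6.** *Let $h\in\mathcal I$. Then $(\mathrm H_0)$ holds. If $(\mathrm H_k)$ holds and $|f_k(h)|\le t_k$, then $(\mathrm H_{k+1})$ holds.*

*Proof of $(\mathrm H_0)$.* Let $V(\psi)\subset B_{L_0}$. Keeping only the configurations without contacts gives $Z^s_{I(\psi)}\ge\frac12Z^\circ_{I(\psi)}$. Also $\mathbb EZ^s(\psi)\le2e^{-\beta H(\psi)}Z^\circ_{I(\psi)}$. Hence $\mathbb Ew^s(\psi)\le4e^{-\beta H(\psi)}$.

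In a chain, the weights with indices of the same parity are independent. Cauchy–Schwarz, subadditivity of the square root and (2) then give $\mathbb E\,\Theta(B_{L_0})^{1/2}\le3|B_{L_0}|$. Markov's inequality proves $(\mathrm H_0)$.

*The induction step* has five parts. Write $B=B_{L_{k+1}}$.

### Step 1. Rough sites are sparse

Let $r$ range over the powers of two, and let $r^*$ be the one in $(2L_{k+1},4L_{k+1}]$. Let $\mathcal A_ru(x)$ be the average of a function $u$ over $x+[0,r)^d$. We claim that
$$\mathbb P\big(|\mathcal A_r\bar X_j(x)|>r^{-6/5}\big)\le Ce^{-R_j}\qquad(r>\rho_j).\tag{12}$$
Put $N=|B_{R_j}|$. By (10) and Jensen's inequality, $\mathbb Ee^{t\bar X_j(x)/N}\le e^{Ct^2}$ for $|t|\le1$. Within each of the $N$ residue classes modulo $2R_j+1$, the variables $\bar X_j(x)$ are independent. Hölder's inequality over the classes gives
$$\mathbb E\exp\big(tN^{-2}r^d\mathcal A_r\bar X_j(x)\big)\le e^{Ct^2r^d}.$$
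Taking $t=\pm r^{-d/2}$ bounds the probability in (12) by $C\exp(-r^{d/2-6/5}N^{-2})$. Since $d\ge3$, we have $d/2-6/5\ge d/10$, and (12) follows. This is the essential use of $d\ge3$.

Call $y$ *$0$-rough* if $B_{2\rho_0}(y)$ contains an irregular site. For $1\le j\le k$, call $y$ *$j$-rough* if at least one of the following holds:

- $\eta_j>\rho_j^{-2}$ somewhere in $B_{2\rho_j}(y)$;
- $|\log\zeta|>R_{j-1}$ somewhere in $B_{3\rho_j}(y)$;
- $|\mathcal A_r\bar X_{j-1}|>r^{-6/5}$ somewhere in $B_{\rho_j}(y)$, for some $r\in(\rho_{j-1},\rho_j]$.

The indicator $\chi_j(y)$ of $j$-roughness depends only on the disorder in $B_{3\rho_j}(y)$. Set $\pi_{-1}=\pi_0$. Lemma 3(a), $(\mathrm H_k)$ and (12) give $\mathbb E\chi_j\le\pi_{j-1}^{1/3}$. Put
$$W(y)=\sum_{j\le k}\rho_j^2\chi_j(y),\qquad W(T)=\sum_{y\in T}W(y).$$
We define two events.

- $\mathcal G_1$: throughout $B_{10L_{k+1}}$ we have $|\log\zeta|\le R_k$, and $|\mathcal A_r\bar X_k|\le r^{-6/5}$ for all $r\in(\rho_k,r^*]$.
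- $\mathcal G_2$: every connected $T\subset B$ satisfies $W(T)\le\varepsilon^3|T|+\rho_k^{d+3}$.

Each fails with probability at most $\pi_{k+1}/6$. For $\mathcal G_1$ this is a union bound.

For $\mathcal G_2$, fix $j$ and tile $\mathbb Z^d$ by cubes of side $v=\lfloor\pi_{j-1}^{-1/(3d)}\rfloor$. Let $N=|B_{3\rho_j}|$. For a union $E$ of $i$ cubes, Hölder's inequality over residue classes gives $\mathbb E\exp(N^{-1}\sum_E\chi_j)\le e^{2i}$.

A connected $T\subset B$ is covered by a connected family of $i\le C_d(1+|T|/v)$ cubes meeting $B$. For each $i$ there are at most $|B|C_d^i$ such families. So, outside an event of probability $|B|e^{-R_k}$, every connected $T\subset B$ satisfies
$$\sum_{y\in T}\chi_j(y)\le C\rho_j^d\big(\pi_{j-1}^{1/(3d)}|T|+R_k\big).$$
Multiply by $\rho_j^2$ and sum over $j\le k$. Since $\pi_0^{1/(3d)}=\varepsilon^4$, this gives the inequality in $\mathcal G_2$.

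### Step 2. Volume sums are bounded by boundary sums

We show that on $\mathcal G_1$, every $A\subset B$ satisfies
$$\Big|\sum_{x\in A}X_k(x,A)\Big|\le\tfrac12|\partial A|+W(\partial A).\tag{13}$$

Let $u$ be any function and $e$ a unit coordinate vector. Telescoping along the maximal segments of $A$ in direction $e$ gives
$$\Big|\sum_{x\in A}\big(u(x)-u(x+e)\big)\Big|\le\sum_{y\in\partial A}\big(|u(y)|+|u(y+e)|\big).$$
Write $u=\mathcal A_{r^*}u+\sum_{r<r^*}(\mathcal A_ru-\mathcal A_{2r}u)$. The function $\mathcal A_{2r}u$ is the average of the translates of $\mathcal A_ru$ by the vectors of $\{0,r\}^d$, and each of these translations consists of at most $dr$ unit steps. For the term $\mathcal A_{r^*}u$, note that every segment of $A$ has at most $r^*$ points. We obtain
$$\Big|\sum_{x\in A}u(x)\Big|\le C_d\sum_{y\in\partial A}\sum_{r\le r^*}r\max_{B_r(y)}|\mathcal A_ru|.\tag{14}$$

Apply (14) to $u=\bar X_k$. Let $j(r)$ be the largest $j\le k$ with $\rho_j<r$, or $-1$ if there is none. At scale $r$ we use
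$$|\bar X_k-\bar X_{j(r)}|\le\sum_{j(r)<j\le k}(\eta_j+\mathbb E\eta_j).$$
Moreover, replacing $A$ by $\mathbb Z^d$ changes $X_j(x,A)-X_{j-1}(x,A)$ only if $x$ is within distance $R_j$ of $\partial A$, and then by at most $2\eta_j(x)$. So the left side of (13) is at most the sum over $y\in\partial A$ of
$$r^*|f_k|+C\sum_{j\le k}\rho_j\max_{B_{2\rho_j}(y)}(\eta_j+\mathbb E\eta_j)+C\sum_{\rho_0<r\le r^*}r\max_{B_r(y)}|\mathcal A_r\bar X_{j(r)}|.$$

If $y$ is not $j$-rough for any $j\le k$, then by (11) this expression is at most
$$r^*t_k+C\sum_j\rho_j^{-1}+C\sum_{r>\rho_0}r^{-1/5}\le\tfrac12 .$$
Otherwise let $J$ be the largest index for which $y$ is rough. The terms with $j>J$ or $r>\rho_J$ obey the same bounds as before. Also $|\log\zeta|\le R_J$ on $B_{3\rho_J}(y)$: for $J<k$ because $y$ is not $(J+1)$-rough, and for $J=k$ by $\mathcal G_1$. By (10), the remaining terms total at most $C\rho_JR_J^{d+1}\le\rho_J^2\le W(y)$. This proves (13).

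### Step 3. Skeletons

Let $\mathcal D$ be the collection of unions of at most $2b^2$ balls $B_{2L_k}(x)$ with $x\in B$, including the empty union. Fix $D\in\mathcal D$, a value of $s$, and a wall $\psi$ with hull in $B$.

Consider a configuration contributing to $Z^s(\psi)$. The *level* of one of its walls is $s$ plus the sum of the wall's ancestors, which is constant on its hull. The *skeleton* $\Gamma$ is built as follows. Start with $\psi$. Repeatedly add any child of a selected wall that has a hull meeting $D$, or that is large and has an unstable level.

Let $\phi_\Gamma$ be the sum of the walls of $\Gamma$, and put
$$\hat S=(D\cap V(\psi))\cup\bigcup_{\psi'\in\Gamma}S(\psi'),\qquad U_m=\{x\in V(\psi)\setminus\hat S:|s+\phi_\Gamma(x)|=m\}.$$
Let $U=U(\Gamma)$ be the union of the $U_m$ with $m$ unstable. We need three facts.

**(S1)** *We have $\partial U_m\subset\hat S$. Each unselected wall has its hull in a single $U_m$, and is not large if $m$ is unstable.*

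The first claim holds because $\phi_\Gamma$ is constant across every edge that has an endpoint outside the carriers. For the second, consider an unselected child of a selected wall. Its hull avoids $\hat S$, and $s+\phi_\Gamma$ equals its level there. So the claim holds for this wall, and hence for its descendants.

**(S2)** *Every component of $\hat S\cup U$ contains $S(\psi)$, or a point of $D$, or the carrier of a wall of $\Gamma$ whose hull meets $D$.*

Let $x$ be the first point of the component, and suppose $x\notin D\cup S(\psi)$. Then $x'=x-(1,0,\dots,0)$ lies in $V(\psi)\setminus(\hat S\cup U)$, so $s+\phi_\Gamma(x')$ is stable. Therefore $x\notin U$, and $x$ is the first point of the carrier of some $\psi'\in\Gamma\setminus\{\psi\}$. The level of $\psi'$ equals $s+\phi_\Gamma(x')$, which is stable. So $\psi'$ was selected because its hull meets $D$.

**(S3)** *Summing over all skeletons with root $\psi$,*
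$$\sum_\Gamma e^{-\beta H(\Gamma)/8-a|U(\Gamma)|/8}\le e^{-\beta H(\psi)/8+|D\cap V(\psi)|}.$$

First choose the walls other than $\psi$ whose hulls meet $D$. By (2), the total weight of these choices is at most $e^{|D\cap V(\psi)|}$.

Then scan $V(\psi)\setminus D$ in lexicographic order, revealing each remaining wall of $\Gamma$ at its first point. Call the current site *open* if it lies in no known carrier and the known walls give it an unstable height. Ancestors are revealed before their descendants. Hence every remaining wall is large and begins at an open site, and every open site at which no wall begins belongs to $U$.

So $\Gamma$ is determined by one decision at each open site. By (2), the weights of the possible decisions sum to at most $e^{-a/8}+e^{-\ell}\le1$. This proves (S3).

With contacts determined by $s+\phi_\Gamma$, put
$$M(\Gamma)=\prod_{x\in\hat S}(e^{-h}\zeta_x)^{\delta_x}\prod_{m\text{ unstable}}M^m_{U_m}.$$
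The factors depend on disjoint subsets of $V(\psi)$, so $\mathbb E\sqrt{M(\Gamma)}\le1$. Define
$$\mathcal S_D=\sum_s\ \sum_{\text{chains in }B}\ \prod_i\ \sum_{\Gamma_i\text{ with root }\psi_i}M(\Gamma_i)\,e^{-\beta H(\Gamma_i)/2-a|U(\Gamma_i)|/2}.$$
Cauchy–Schwarz between odd and even indices gives $\mathbb E\prod_iM(\Gamma_i)^{1/4}\le1$. A site lies in at most two hulls of a chain. So (S3) and (2) give $\mathbb E\mathcal S_D^{1/4}\le2|B|e^{2|D|}$. By Markov's inequality and a union bound, the event
$$\mathcal G_3=\{\mathcal S_D\le e^{8|D|+4R_k}\text{ for all }D\in\mathcal D\}$$
fails with probability at most $\pi_{k+1}/6$. Let $\mathcal G=\mathcal G_1\cap\mathcal G_2\cap\mathcal G_3$.

### Step 4. A Peierls estimate

Call a set $A$ *balanced* if $|\Delta(A)|\le|\partial A|+W(\partial A)$.

**Claim.** *Assume $\mathcal G$. Let $\Lambda\subset B$ and $D\in\mathcal D$. If every proper subset of $\Lambda$ that avoids $D$ is balanced, then*
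$$\Theta(\Lambda)\le\exp\big((1+|D|)\sqrt{L_k}\big).\tag{15}$$

Let $V(\psi)\subset\Lambda$. Use (S1), the equality case of (3), and the symmetry $m\mapsto-m$. The configurations with skeleton $\Gamma$ then contribute to $Z^s(\psi)$ at most
$$e^{-\beta H(\Gamma)}\prod_{x\in\hat S}\zeta_x^{\delta_x}\cdot Z^n_{U_n}Z^{n+1}_{U_{n+1}}\prod_{m\text{ unstable}}Y^m_{U_m}.$$
Apply Lemma 4 to each $Y^m_{U_m}$. By (3), the product of the resulting partition functions is at most $Z^n_{A_-}Z^{n+1}_{A_+}$, where $A_-=\bigcup_{m\le n}U_m$ and $A_+=\bigcup_{m>n}U_m$.

Both sets lie in $I(\psi)\setminus D$, so they are balanced. Their boundaries lie in $\hat S$. Therefore
$$Z^n_{A_-}Z^{n+1}_{A_+}\le Z^s_{I(\psi)}e^{|\hat S|+W(\hat S)}.$$
Also $\sum_m|\partial U_m|\le2d|\hat S|$, and $W\ge1$ at irregular sites. We conclude that
$$w^s(\psi)\le\sum_\Gamma M(\Gamma)\exp\big(-\beta H(\Gamma)-a|U|+(2d+2)|\hat S|+CW(\hat S\cup U)\big).\tag{16}$$

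Now take a chain $(\psi_i)$ with skeletons $\Gamma_i$, and let $T_i$ be the corresponding sets $\hat S\cup U$. Any point of a hull can be joined to the carrier by a segment inside the hull, of length at most the diameter. Use such segments to connect consecutive carriers $S(\psi_i)$, and to connect to $D$ every skeleton wall whose hull meets $D$.

By (S2), this produces a set $T$ with $\bigcup_i T_i\subset T\subset B$ that has at most $1+|D|$ components and satisfies
$$|T|\le|D|+\sum_i\big(C_dH(\Gamma_i)+|U(\Gamma_i)|\big).$$
By $\mathcal G_2$,
$$\sum_iW(T_i)\le2W(T)\le2\varepsilon^3|T|+2(1+|D|)\rho_k^{d+3}.$$
Multiply the bounds (16) along the chain and insert this estimate. Using $\varepsilon^3=o(a)$ and the first inequality of (2), we get
$$\Theta(\Lambda)\le1+\mathcal S_D\exp\big(C(1+|D|)\rho_k^{d+3}\big).$$
Since $\rho_k^{d+3}\le L_k^{2/5}$, the event $\mathcal G_3$ gives (15).

### Step 5. Closing the induction

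Assume $\mathcal G$. Call $A\subset B$ *clean* if it contains no $k$-bad site. We prove by induction on $|A|$ that clean sets are balanced. The empty set is balanced.

Let $A$ be clean and nonempty. Its proper subsets are balanced, so (15) with $D=\emptyset$ gives $\Theta(A)\le e^{\sqrt{L_k}}$. For $x\in A$, the triangle inequality and (9) give
$$\operatorname{err}_x(A,R_k)\le\operatorname{err}_x(A,L_k)+\operatorname{err}_x(A\cap B_{L_k}(x),R_k)\le8e^{-L_k+2\sqrt{L_k}}+8e^{-R_k/2}\le e^{-R_k/3}.\tag{17}$$
Thus $|\Delta(A)-\sum_{x\in A}X_k(x,A)|\le|B|e^{-R_k/3}\le\frac12$. By (13), $A$ is balanced.

If $\mathcal G$ holds and $B$ is clean, then (17) gives $\eta_{k+1}(0)\le e^{-R_k/3}$. This inequality therefore fails with probability at most $|B|\pi_k+\pi_{k+1}/2\le\pi_k^{1/2}$.

If $\mathcal G$ holds and some $D\in\mathcal D$ covers all the $k$-bad sites of $B$, then (15) gives
$$\Theta(B)\le\exp(CL_k^{d+1/2})\le e^{R_{k+1}/4},$$
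so $0$ is not $(k+1)$-bad. If no such $D$ exists, then $B$ contains $2b^2+1$ sites that are $k$-bad and have mutual distances greater than $2L_k$. By independence, this has probability at most $(|B|\pi_k)^{2b^2+1}\le\pi_{k+1}/2$. Since $\mathbb P(\mathcal G^c)\le\pi_{k+1}/2$, we have proved $(\mathrm H_{k+1})$. ∎

## 5. Proof of Theorem 1

**Choice of $h_n$.** We construct nested compact intervals $\mathcal I_k\subset\mathcal I$ such that:

- $(\mathrm H_k)$ holds and $|f_k|\le t_k$ on $\mathcal I_k$;
- $f_k=-t_k$ at the left endpoint and $f_k=t_k$ at the right endpoint.

By Lemma 5, $f_0\le-c\varepsilon^{9/4}$ at the left endpoint of $\mathcal I$, and $f_0\ge c\varepsilon^{9/4}$ at the right endpoint. Since $t_0\le\varepsilon^7$, continuity provides $\mathcal I_0$.

Given $\mathcal I_k$, Proposition 6 gives $(\mathrm H_{k+1})$ on it, and (11) gives $|f_{k+1}-f_k|\le t_k/2$ there. Since $t_{k+1}<t_k/2$, continuity provides $\mathcal I_{k+1}\subset\mathcal I_k$.

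Choose $h_n\in\bigcap_k\mathcal I_k$. Then $|f_0(h_n)|\le\varepsilon^7$, and Lemma 5 proves (a). In particular $h_n$ is eventually decreasing.

**Coexistence.** Let $h=h_n$ and $B_{R_0}(x)\subset\Lambda$. By (11),
$$\mathbb E\,\mathrm{TV}^s_x(\Lambda,R_0)\le\sum_{j\ge1}\mathbb E\eta_j\le\varepsilon^7.$$
Combining this with Lemma 3 and (4), we get
$$\mathbb E\mu^s_\Lambda(\delta_x)=p_s+O(\varepsilon^{7/5}),\qquad s=n,n+1.\tag{18}$$
By (2) and Lemma 2(b), $P_{B_{R_0}}(\phi_0=0,\mathcal N=0)\ge1-10^{-d}-o(1)$. If $0$ is regular, Lemma 3(b) then gives $\mu^s_{B_{R_0}}(\phi_0=0)\ge0.99$. The bound on $\mathrm{TV}^s_0$ now proves (c).

**The jump.** The convex functions $h\mapsto|B_N|^{-1}\mathbb E\log(Z^s_{B_N}/Z^\circ_{B_N})$ converge to $F$. So every limit point of their derivatives at $h_n$ lies in $[F'(h_n-),F'(h_n+)]$. By (18),
$$F'(h_n+)\ge p_n-O(\varepsilon^{7/5}),\qquad F'(h_n-)\le p_{n+1}+O(\varepsilon^{7/5}).$$
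The reverse bounds follow from $F'(h_n+)\le F'(h_{n-1}-)$ and $F'(h_n-)\ge F'(h_{n+1}+)$. This proves (b).

**Critical behaviour.** By (b), $F'=p_n+O(p_n^{4/3})$ almost everywhere on $(h_n,h_{n-1})$. By Lemma 2(b) and (a), the slopes of $G$ are $p_n+O(p_n^{3/2})$, and its corners lie within $O(p_n^{4/3})$ of the points $h_n$. Hence
$$\int_{h_n}^{h_{n-1}}|F'-G'|=O(p_n^{7/3}).$$
Summing over $n$ and using $F(0)=G(0+)=0$ proves (d). ∎

## 6. Proof of Theorem 2

Now $d=2$ and the boundary height is $0$. The notation of Sections 2–5 is no longer in force, and constants may depend on $h$. We use two published results.

- By [L], $F(h)>0$ for $h>0$, and $F(h)=O(h^2)$ as $h\downarrow0$.
- By [LO, Theorem 2.8], the law of $|\phi|$ in the finite-volume pure model with zero boundary condition satisfies the FKG lattice condition.

By the first result and convexity, it suffices to prove that $F$ is differentiable at each $h>0$.

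The lattice condition is unaffected by single-site weights, so $|\phi|$ is positively associated under $\nu_\Lambda$. Shrinking $\Lambda$ amounts to conditioning on a decreasing event. Hence the law of $|\phi|$ increases stochastically with $\Lambda$. It also decreases stochastically with $h$.

**Lemma 7.** *For $h>0$, $\ \sup_N|B_N|^{-1}\sum_x\mathbb E\nu_{B_N}(|\phi_x|)<\infty$.*

*Proof.* We use the level-line decomposition [L, §3.1]. It writes $\phi=\sum_i\pm\mathbf 1_{A_i}$, where $A_i\subset B_N$ is the interior of a closed dual contour $\gamma_i$, repetitions being allowed. Any two of the $A_i$ are nested or disjoint, and $H(\phi)=\sum_i|\gamma_i|$. At most $C_d^k$ contours of length $k$ surround a given site.

Let $J=J(\phi)$ be a subcollection of the contours of $\phi$, drawn from a fixed class $\mathcal J$ of signed contours. Let $|J|$ be its total length, and let $\phi'$ be the sum over the other contours. Then $H(\phi')\le H(\phi)-|J|$, and the pair $(\phi',J)$ determines $\phi$. Writing $\nu=\nu_{B_N}$, we obtain
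$$\nu\Big[\exp\Big(\tfrac\beta2|J|-\sum_x|\log\zeta_x|\,|\delta_x(\phi)-\delta_x(\phi')|\Big)\Big]\le\prod_{\gamma\in\mathcal J}(1-e^{-\beta|\gamma|/2})^{-1}.\tag{19}$$

Let $M$ be a large integer. Call a contour *short* if its length is at most $M^{1/4}$, and *long* otherwise. Write $\phi=\phi^{\rm short}+\phi^{\rm long}$ accordingly. Applying (19) to the short contours surrounding $x$ gives
$$\nu(|\phi^{\rm short}_x|\ge M)\le C\exp\Big(-\tfrac\beta2M+\sum_{y\in B_{M^{1/4}}(x)}|\log\zeta_y|\Big).$$
The sum has $O(\sqrt M)$ terms, so
$$\mathbb E\big[(1+|\log\zeta_x|)\,\nu(|\phi^{\rm short}_x|\ge M)\big]\le Ce^{-M}.\tag{20}$$

The long contours around a site $x$, read from the outside in, are the steps of a $\pm1$ walk from $0$ to $\phi^{\rm long}_x$. Fix an order among repeated contours. Then the step attached to a contour does not depend on $x$. Call a long contour *high* if its step is not contained in $[-M,M]$.

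Deleting the high contours truncates $\phi^{\rm long}$ to $[-M,M]$. This can change $\delta_x$ only where $|\phi^{\rm short}_x|\ge M$. By (19), Jensen's inequality and (20), the expected total length of the high contours is at most $C|B_N|e^{-M^{1/4}}$.

Let $r=M^2$. Call $x$ *exceptional* if $B_{r+1}(x)$ contains a site with $|\phi^{\rm short}|\ge M$, or an edge crossed by a high contour. The expected number of exceptional sites is at most $CM^4e^{-M^{1/4}}|B_N|$.

Suppose $x$ is not exceptional and $3M\le|\phi_x|\le6M$. The sum of the high contours is constant and nonzero on $B_{r+1}(x)$, so $\phi^{\rm long}$ is constant there. Hence $0<|\phi|\le8M$ on $B_{r+1}(x)$. In particular this ball lies in $B_N$.

Condition on $\phi$ outside $B_r(x)$, with $|\phi|\le8M$ on $\partial B_r(x)$. The probability that $B_r(x)$ contains no contact is then at most
$$e^{CMr}\,\mathcal Z^\circ_{B_r(x)}/\mathcal Z^0_{B_r(x)}.$$
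By the Efron–Stein inequality, $\operatorname{Var}\log\mathcal Z^0_{B_r}\le Cr^2$. So $\log(\mathcal Z^0_{B_r}/\mathcal Z^\circ_{B_r})\ge F(h)|B_r|/2$ outside an event of probability $Cr^{-2}$. When this inequality holds, the displayed bound is at most $e^{CM^3-cM^4}$.

Altogether, the expected fraction of sites with $3M\le|\phi_x|\le6M$ is $O(M^{-4})$, uniformly in $N$. Summing over dyadic $M$ proves the lemma. ∎

Fix $h>0$. Let $\nu_\Lambda^{t,\omega}$ and $\mathcal Z_\Lambda(t,\omega)$ denote the measure and the partition function at parameter $t$. For every $\omega$, monotonicity allows us to define the translation-covariant quantities
$$q^t_x=\lim_{\Lambda\uparrow\mathbb Z^2}\nu_\Lambda^{t,\omega}(\delta_x),\qquad q^\pm_x=\lim_{t\to h\pm}q^t_x,\qquad m_x=\lim_{\Lambda\uparrow\mathbb Z^2}\nu_\Lambda^{h/2,\omega}(|\phi_x|).$$
Lemma 7 and monotonicity give $\mathbb Em_0<\infty$. The mean contact fraction in $B_N$ converges to $\mathbb Eq_0^t$. Hence $\mathbb Eq^t_0\in[F'(t-),F'(t+)]$, and so $\mathbb Eq_0^\pm=F'(h\pm)$. Also $q_x^+\ge q_x^-$.

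Suppose, for a contradiction, that $\mathbb P(q^+_0>q^-_0)>0$. For environments $\omega,\tilde\omega$ that differ at finitely many sites, put
$$K^\pm(\omega,\tilde\omega)=\lim_{t\to h\pm}\lim_{\Lambda\uparrow\mathbb Z^2}\log\frac{\mathcal Z_\Lambda(t,\omega)}{\mathcal Z_\Lambda(t,\tilde\omega)}=\alpha\sum_x(\omega_x-\tilde\omega_x)\int_0^1q_x^\pm\big(\tilde\omega+u(\omega-\tilde\omega)\big)\,du.$$
Let $K=K^+-K^-$. It is antisymmetric and satisfies $K(\omega,\hat\omega)=K(\omega,\tilde\omega)+K(\tilde\omega,\hat\omega)$.

Let $\omega^A$ be $\omega$ with the coordinates in $A$ replaced by those of an independent copy $\omega'$. Let $\mathcal F_A$ be the $\sigma$-field generated by $(\omega_x)_{x\in A}$. Set
$$\Phi_N=(2N+1)^{-1}\,\mathbb E\big[K(\omega,\omega^{B_N})\mid\mathcal F_{B_N}\big].$$

**Upper bound.** Let $\omega$ and $\tilde\omega$ agree outside $B_N$. Changing the boundary values of $B_N$ from $\phi$ to $0$ changes its log-partition function by at most $\beta\sum_{y\in\partial B_N}|\phi_y|$. Conditioning on $\phi$ outside $B_N$ and applying Jensen's inequality, we get for $t\ge h/2$ and $\Lambda\supset B_N$
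$$\log\frac{\mathcal Z_\Lambda(t,\omega)}{\mathcal Z_\Lambda(t,\tilde\omega)}\le\log\frac{\mathcal Z_{B_N}(t,\omega)}{\mathcal Z_{B_N}(t,\tilde\omega)}+2\beta\sum_{y\in\partial B_N}m_y(\omega).$$
Apply this to both terms of $K(\omega,\tilde\omega)=K^+(\omega,\tilde\omega)+K^-(\tilde\omega,\omega)$. The finite-volume ratios cancel, leaving
$$K(\omega,\tilde\omega)\le2\beta\sum_{y\in\partial B_N}\big(m_y(\omega)+m_y(\tilde\omega)\big).$$
By the $L^1$ ergodic theorem along the four sides of $B_N$, the variable $\Phi_N$ is bounded above by a variable that converges in $L^1$ to $16\beta\,\mathbb Em_0$. Hence
$$\mathbb P(\Phi_N>16\beta\,\mathbb Em_0+1)\to0.\tag{21}$$

**Gaussian limit.** Let $D_x=\mathbb E[K(\omega,\omega^{\{x\}})\mid\omega_y,\ y\le x]$. This field is stationary and square-integrable. By antisymmetry, $\mathbb E[D_x\mid\omega_y,\ y<x]=0$. Resampling the sites of $B_N$ one at a time, from last to first, gives
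$$(2N+1)\Phi_N=\sum_{x\in B_N}\mathbb E[D_x\mid\mathcal F_{B_N}].$$
The differences $D_x-\mathbb E[D_x\mid\mathcal F_{B_N}]$ are orthogonal. Their $L^2$ norms are bounded, and tend to zero as the distance from $x$ to $\partial B_N$ grows. So
$$\Phi_N-|B_N|^{-1/2}\sum_{x\in B_N}D_x\to0\quad\text{in }L^2.$$
The ergodic theorem gives $|B_N|^{-1}\sum_{B_N}D_x^2\to\mathbb ED_0^2$, and stationarity gives $\mathbb E\max_{B_N}D_x^2=o(|B_N|)$. Under these two conditions the martingale central limit theorem [M] applies. Thus $\Phi_N$ converges in law to a centred Gaussian of variance $\mathbb ED_0^2$.

It remains to show that this variance is positive. Changing $\omega_0$ acts on $q_0^+$ and $q_0^-$ by the same increasing Möbius bijection of $[0,1]$. So the event $\{q_0^+>q_0^-\}$ does not depend on $\omega_0$. Using antisymmetry and the integral formula for $K$,
$$\mathbb E[D_0\,\omega_0]=\tfrac12\,\mathbb E\big[(\omega_0-\omega_0')K(\omega,\omega^{\{0\}})\big]>0.$$
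The Gaussian limit is therefore non-degenerate, which contradicts (21). Hence $F'(h+)=F'(h-)$. ∎
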